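\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\ }
\newcommand{\fin}{\hfill$\blacksquare$\par\medskip}

\begin{document}
\begin{center}
\textbf{\LARGE Global stability and a global bifurcation structure of the infinite dimensional Kuramoto model}

\medskip
Claude. Autonomous unpublished manuscript

\bigskip
\textbf{Abstract}
\end{center}

The infinite dimensional Kuramoto model with an even and unimodal frequency density $g$ is studied without any smallness assumption on the initial condition. Below the transition point $K_c=2/(\pi g(0))$, the order parameter is shown to tend to zero for every initial probability measure, with no smoothness assumption on $g$. For every $K$, the root mean square of the order parameter satisfies Kuramoto's self-consistency equation as an inequality, up to an explicit error. Above $K_c$, the asymptotic behavior is determined in three cases: for smooth $g$ and $K$ close to $K_c$, for smooth positive $g$ and large $K$, and for mixtures of Lorentzian distributions and all $K>K_c$. In these cases the modulus of the order parameter converges, for every initial density, either to zero or to Kuramoto's value, and the latter happens on an open dense set. The proofs rest on a trace formula for the Dirac system behind the characteristic curves.

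\medskip\noindent
\textbf{Keywords}: Kuramoto model; synchronization; global stability; bifurcation; trace formula; Volterra equation

\tableofcontents

\section{Introduction}

The standard model for the onset of synchronization is Kuramoto's system \cite{Kur}
\[
\frac{d\theta_j}{dt}=\omega_j+\frac KN\sum_{l=1}^N\sin(\theta_l-\theta_j),\qquad j=1,\dots,N,
\]
with phases $\theta_j\in S^1$, natural frequencies $\omega_j$ and a coupling strength $K>0$. In the limit $N\to\infty$, the state is a probability measure $f_t$ on $S^1\times\R$ whose $\omega$-marginal is a fixed density $g$ (see Sec.2). Its coherence is measured by the \textit{order parameter} $\eta(t)=\int e^{i\theta}df_t$.

Unless otherwise stated, $g$ is bounded, even, nonincreasing on $[0,\infty)$ and continuous at $0$. Put
\[
K_c=\frac{2}{\pi g(0)},\qquad \Phi(b)=b\int_{-1}^1g(bs)\sqrt{1-s^2}\,ds .
\]
Kuramoto's \textit{self-consistency equation} for a steady value $r=|\eta|$ is
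\begin{equation}\label{sc}
r=\Phi(Kr).
\end{equation}
The function $\Phi(b)/b$ decreases continuously from $1/K_c$ to $0$, and strictly so unless $g$ is constant on $(0,b)$. Thus (\ref{sc}) has a unique positive root $r_K$ when $K>K_c$. The global form of Kuramoto's prediction reads as follows; see \cite{Str,DF}.

\head{Global Kuramoto conjecture.}
(I) If $K<K_c$, then $\eta(t)\to0$ for every initial condition. (II) If $K>K_c$, then $|\eta(t)|\to r_K$ for generic initial conditions.
\medskip

Chiba \cite{Chi} proved a local version. He assumed that $g$ is Gaussian or rational, that $f_0=h(d\theta)g(\omega)d\omega$ with $h$ close to the uniform distribution, and, for (II), that $K$ is close to $K_c$. He left the global problem open. We prove (I) completely, an upper bound corresponding to (II) for all $K$, and (II) itself in three cases.

An initial condition is called \textit{regular} if $f_0=\rho(\theta,\omega)h(d\theta)d\omega$ for some probability measure $h$ on $S^1$ and some $\rho\in L^1(h\otimes d\omega)$. All densities are regular, and so are all products $h(d\theta)g(\omega)d\omega$.

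\head{Theorem 1.1 (global stability of the de-synchronous state).}

\noindent(i) If $0<K<K_c$, then for every initial probability measure with marginal $g$,
\begin{equation}\label{L2}
\int_0^\infty|\eta(t)|^2dt\le\frac{2\log2}{K(1-K/K_c)},\qquad\lim_{t\to\infty}\eta(t)=0 .
\end{equation}
This holds for an arbitrary bounded density $g$ if $K_c$ is replaced by $2/(\pi\|g\|_\infty)$.

\noindent(ii) If in addition $g$ is Gaussian or rational and $f_0=h(d\theta)g(\omega)d\omega$, with $h$ arbitrary, then $\eta(t)$ decays exponentially.

\noindent(iii) If $K=K_c$ and $g(\omega)<g(0)$ for $\omega\ne0$, then $\eta(t)\to0$ for every regular initial condition.

\head{Theorem 1.2 (self-consistency inequality).}
For every $K>0$, every initial probability measure with marginal $g$, and all $s\ge0$, $T>0$, the root mean square $r=(T^{-1}\int_s^{s+T}|\eta|^2dt)^{1/2}$ satisfies
\begin{equation}\label{sci}
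r^2\le r\,\Phi(Kr)+\frac{2\log2}{KT}.
\end{equation}
In particular, $\limsup_{T\to\infty}T^{-1}\int_0^T|\eta|^2dt\le r_K^2$ when $K>K_c$.
\medskip

The steady partially locked state, for which $|\eta|\equiv r_K$, shows that both the threshold in Thm.1.1 and the last bound are optimal.

\head{Theorem 1.3 (global bifurcation).}
There are constants $\varepsilon_0,K_1>0$, depending only on $g$, with the following property. Suppose that one of the conditions below holds.

\noindent(a) $g\in W^{4,1}(\R)$, $g(\omega)<g(0)$ for $\omega\ne0$, and $K_c<K<K_c+\varepsilon_0$.

\noindent(b) $g>0$, $(1+\omega^2)g^{(j)}\in L^1(\R)$ for $0\le j\le4$, and $K>K_1$.

\noindent(c) $g(\omega)=\int_0^\infty\frac{y}{\pi(\omega^2+y^2)}\varrho(dy)$ for a probability measure $\varrho$ on $(0,\infty)$, and $K>K_c$.

\noindent Then for every regular initial condition, either $\eta(t)\to0$ or $|\eta(t)|\to r_K$ as $t\to\infty$. Among the probability densities with marginal $g$, those for which $|\eta(t)|\to r_K$ form an open dense set in the $L^1$ topology.
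\medskip

Some comments on these statements follow.

\noindent$\bullet$ Case (a) includes all even unimodal densities treated in \cite{Chi}. If $g''(0)<0$, expanding (\ref{sc}) gives $r_K=\sqrt{-16/(\pi K_c^4g''(0))}\sqrt{K-K_c}+O(K-K_c)$. The Gaussian also satisfies (b). Case (c) includes the symmetric stable laws of index at most one.

\noindent$\bullet$ The alternative $\eta\to0$ cannot be removed, even for small data: $\eta\equiv0$ if $f_0$ is invariant under $\theta\mapsto\theta+\pi$. Regularity cannot be dropped either, because of the unstable singular steady states described in \cite{DF}.

\noindent$\bullet$ Part (II) of the conjecture is not proved in full. For the Gaussian, it remains open on the compact interval $K_c+\varepsilon_0\le K\le K_1$, where we obtain only Thm.1.2.
\medskip

We now compare the theorems with earlier work. The linear theory is due to Strogatz and Mirollo \cite{SM}. After \cite{Chi}, local stability of the de-synchronous state was extended to finitely differentiable data by Fernandez, G\'erard-Varet and Giacomin \cite{FGG} and by Dietert \cite{Die}, who also constructed a center-unstable manifold for analytic $g$. Local stability of the partially locked states for all $K>K_c$ was proved in \cite{DFG,Die2}.

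Global decay for small $K$ was shown in \cite{FGG,BCM}. The closest result to Thm.1.1 is Dietert's energy estimate \cite{Die}. It gives $\eta\in L^2$ for data of finite energy when $K<K_{ec}:=2/\int_0^\infty|k(\tau)|d\tau$, where
\begin{equation}\label{k}
k(\tau)=\int_\R e^{i\omega\tau}g(\omega)d\omega .
\end{equation}
See \cite{DF} for the endpoint $K=K_{ec}$. The equality $K_{ec}=K_c$, mentioned in \cite{DF} for even unimodal $g$, holds only when $k\ge0$, as for the Gaussian and the Lorentzian. One has $K_{ec}<K_c$ for $g\propto1/(1+\omega^4)$, and $K_{ec}=0$ for the uniform distribution.

Above $K_c$, Ott and Antonsen \cite{OA1,OA2} reduced the Lorentzian case with analytic data to an explicitly solvable equation. Morales and Poyato \cite{MP} proved convergence, with a rate, for compactly supported $g$ and $C^1$ data when $K$ exceeds a multiple of $|\eta(0)|^{-3}$. In Thm.1.3 the range of $K$ is independent of the initial condition, but no rate is obtained.

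Our method is as follows. The characteristic flow consists of M\"obius maps \cite{MMS} and extends to complex frequencies \cite{OA1,Chi}. It is the projective action of a Dirac system with potential $K\eta/2$. Let $\ell(\omega)\ge0$ be the logarithmic growth of that system over a time interval. A classical trace formula expresses $\int\ell\,d\omega$ by $\int|\eta|^2dt$. The definition of $\eta$ expresses $\int g\ell\,d\omega$ by the same quantity, up to a boundary term; this is a logarithmic counterpart of an $L^2$ identity in \cite{Die}. Comparing the two gives exactly $K_c$. Among all potentials with given $L^2$ norm, $\ell$ is no more concentrated than a semicircle, and this gives Thm.1.2. For Thm.1.3, we pass to a limit equation on the whole time axis and classify its solutions.

Sec.2 introduces the model and the M\"obius flow. The trace formula is applied in Sec.3. Sec.4 treats the limit equation and the case $K=K_c$, and Sec.5 completes the proof of Thm.1.3.

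\section{Continuous model}

The continuous model is
\begin{equation}\label{model}
\frac{\partial f_t}{\partial t}+\frac{\partial}{\partial\theta}\Bigl(\bigl(\omega+K\im(\eta(t)e^{-i\theta})\bigr)f_t\Bigr)=0,\qquad\eta(t)=\int e^{i\theta}df_t .
\end{equation}
For every initial probability measure it has a unique global weak solution. This solution is the image of $f_0$ under the characteristic flow, and $\eta$ depends continuously on $f_0$, locally uniformly in $t$ \cite{Lan,Die}. The same is true backward in time. The characteristic flow is a diffeomorphism in $\theta$ depending continuously on $\eta$, so the time $t$ map is a homeomorphism of the set of densities in $L^1$.

Put $q=K\eta/2$. Along a characteristic curve, $w=e^{i\theta}$ solves
\begin{equation}\label{ric}
\dot w=i\lambda w+q-\bar qw^2
\end{equation}
with $\lambda=\omega$. Since $|\dot w|\le|\omega|+K$,
\begin{equation}\label{equi}
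|\eta(t)-\eta(s)|\le\int g(\omega)\min\{2,(|\omega|+K)|t-s|\}d\omega .
\end{equation}

We study (\ref{ric}) for an arbitrary continuous function $q$ and for $\lambda=x+iy$, $y\ge0$. Its solutions satisfy
\begin{equation}\label{duh}
w(t)=e^{i\lambda(t-s)}w(s)+\int_s^te^{i\lambda(t-\tau)}(q-\bar qw^2)(\tau)d\tau .
\end{equation}
Solutions $w_1,w_2$ corresponding to $q_1,q_2$ satisfy
\begin{equation}\label{diff}
\frac{d}{dt}(w_1-w_2)=(i\lambda-\bar q_1w_1-\bar q_2w_2)(w_1-w_2)+(q_1-q_2)-w_1w_2(\bar q_1-\bar q_2).
\end{equation}
Let $M_{t,s}(w,\lambda)$ be the value at time $t\ge s$ of the solution starting from $w$ at time $s$.

\head{Lemma 2.1.} Let $|w|,|w'|\le1$ and $y\ge0$.

\noindent(i) $M_{t,s}(w,\lambda)$ is well defined, continuous, holomorphic in $\lambda$, and bounded by $1$.

\noindent(ii) There are holomorphic functions $D=D_{t,s}(\lambda)$ and $B=B_{t,s}(\lambda)$, with $|B|<1$, such that
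\begin{equation}\label{DB}
\exp\int_s^t\overline{q(\tau)}M_{\tau,s}(w,\lambda)d\tau=D\,(1+Bw).
\end{equation}
For real $\omega$ we have $|M_{t,s}(0,\omega)|^2=1-|D_{t,s}(\omega)|^{-2}$.

\noindent(iii) $|M_{t,s}(w,\lambda)-M_{t,s}(w',\lambda)|\le2e^{-y(t-s)}$.

\head{Proof.} Solve the Dirac system $\dot u=i\lambda u+qv$, $\dot v=\bar qu$ with $(u,v)(s)=(w,1)$. Then $\frac d{dt}(|v|^2-|u|^2)=2y|u|^2\ge0$. Hence $|u|\le|v|$, $v\ne0$, and $M=u/v$, which proves (i).

The left hand side of (\ref{DB}) is $v(t)$. It is an affine function of $w$ without zeros in the closed disk, so it has the stated form. If $w=0$ and $y=0$, then $|v|^2-|u|^2=1$. This proves (ii).

By (\ref{diff}) with $q_1=q_2$, the function $e^{-i\lambda(t-s)}(M_{t,s}(w,\lambda)-M_{t,s}(w',\lambda))$ is bounded in $y\ge0$. It is holomorphic, and bounded by $2$ on the real axis. The Phragm\'en--Lindel\"of principle gives (iii). \fin

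\section{Trace formula and the transition point}

For a continuous $q$ on $[s,t]$, define real functions $\ell=\ell_{t,s}$ and $\vartheta$ by
\[
\ell(\lambda)+i\vartheta(\lambda)=\log D_{t,s}(\lambda):=\int_s^t\overline{q(\tau)}M_{\tau,s}(0,\lambda)d\tau .
\]
This function is bounded and holomorphic, and $\ell\ge0$ on $\R$ by Lemma 2.1 (ii).

\subsection{Global stability}

The next identity is the classical trace formula for Dirac and Krein systems, also called the nonlinear Plancherel identity; see \cite{Den,TT}. We include the short proof.

\head{Lemma 3.1.} $\displaystyle\int_\R\ell(\omega)d\omega=\pi\int_s^t|q|^2d\tau$.

\head{Proof.} By the Poisson formula and monotone convergence, $y\ell(iy)\to\pi^{-1}\int\ell\,d\omega$ as $y\to\infty$. By (\ref{duh}), $|M_{\tau,s}(0,iy)|\le2\|q\|_\infty/y$ and $yM_{\tau,s}(0,iy)\to q(\tau)$ for $\tau>s$. Thus $y\ell(iy)\to\int_s^t|q|^2d\tau$. \fin

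Now let $q=K\eta/2$ come from a solution of (\ref{model}), so that $\eta(\tau)=\int M_{\tau,s}(e^{i\theta},\omega)df_s$. Take the logarithm of the modulus in (\ref{DB}) with $w=e^{i\theta}$, and integrate with respect to $f_s$. We obtain
\begin{equation}\label{key}
\frac2K\int_s^t|q|^2d\tau=\int g\ell\,d\omega+\int\log|1+Be^{i\theta}|\,df_s\le\int g\ell\,d\omega+\log2 .
\end{equation}

\head{Proof of Thm.1.1 (i), (ii).} By (\ref{key}) and Lemma 3.1,
\[
\Bigl(\frac2K-\pi\|g\|_\infty\Bigr)\int_0^t|q|^2d\tau\le\log2 .
\]
This is the bound in (\ref{L2}). Since $\eta$ is uniformly continuous by (\ref{equi}), it tends to zero.

For (ii), move the $\omega$-integral in $\eta(t)=\iint M_{t,0}(e^{i\theta},\omega)g(\omega)d\omega\,h(d\theta)$ to a line $y=a>0$ below the poles of $g$. On this line, (\ref{duh}) gives
\[
|M_{t,0}|\le\epsilon(t):=e^{-at}+2\int_0^te^{-a(t-s)}|q(s)|ds,
\]
and $\epsilon(t)\to0$ by (i). We also have $|k(t)|\le Ce^{-at}$ and, again by (\ref{duh}),
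\begin{equation}\label{vol}
\Bigl|q(t)-\frac K2\int_0^tk(t-s)q(s)ds\Bigr|\le Ce^{-at}+C\int_0^te^{-a(t-s)}\epsilon(s)^2|q(s)|ds .
\end{equation}
Let $\tilde k(\xi)=\int_0^\infty e^{-\xi\tau}k(\tau)d\tau$. On the imaginary axis $\re\tilde k\le\pi\|g\|_\infty$, and $\tilde k'$ is bounded in $\re\xi\ge-a/2$. Hence $\re(1-K\tilde k/2)\ge c>0$ on some line $\re\xi=-\sigma$ with $0<\sigma<a/2$. Multiply the expression on the left of (\ref{vol}) by $e^{2\sigma t}\bar q$ and integrate over $(0,T)$. Plancherel's theorem and Young's inequality give
\[
\|e^{\sigma t}q\|_{L^2(0,T)}\le C+C\|\epsilon^2e^{\sigma t}q\|_{L^2(0,T)}
\]
uniformly in $T$. As $\epsilon(t)\to0$, it follows that $e^{\sigma t}q\in L^2(0,\infty)$. Then (\ref{vol}) shows that $e^{\sigma t}q$ is bounded. \fin

\subsection{Self-consistency inequality}

\head{Lemma 3.2.} Put $T=t-s$, define $b\ge0$ by $\int_s^t|q|^2d\tau=Tb^2/4$, and let $\ell_b(\omega)=\frac T2\sqrt{(b^2-\omega^2)_+}$. Then
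\[
\int g\ell\,d\omega\le\int g\ell_b\,d\omega=\frac{Tb}2\Phi(b).
\]

\head{Proof.} For real $\omega$, the phase of a unimodular solution of (\ref{ric}) satisfies $\dot\theta=\omega-2\im(\bar qe^{i\theta})$. For fixed $\theta(s)$, the lifted phase $\theta(t)$ is therefore increasing in $\omega$. By the mean value property in $w$, the average of $\theta(t)-\theta(s)$ over $\theta(s)\in S^1$ equals $\omega T-2\vartheta(\omega)$. Hence
\begin{equation}\label{rot}
\vartheta(\omega)-\vartheta(-\omega)\le\omega T,\qquad\omega>0 .
\end{equation}

For $c>0$, take the branch of $\sqrt{\lambda^2-c^2}$ in the upper half plane that is asymptotic to $\lambda$. The function $(\lambda/\sqrt{\lambda^2-c^2}-1)\log D$ is $O(|\lambda|^{-2})$ at infinity and has integrable singularities at $\pm c$. Its integral over $\R$ vanishes by Cauchy's theorem. The real part of this identity is
\[
\int_{|\omega|>c}\frac{|\omega|\,\ell(\omega)}{\sqrt{\omega^2-c^2}}d\omega=\int_\R\ell\,d\omega-\int_{-c}^c\frac{\omega\,\vartheta(\omega)}{\sqrt{c^2-\omega^2}}d\omega .
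\]
The first term on the right is $\pi Tb^2/4$ by Lemma 3.1. The last integral is at most $\pi Tc^2/4$ by (\ref{rot}). Since $\ell\ge0$, we obtain
\begin{equation}\label{abel}
\int_{|\omega|>c}\frac{|\omega|\,\ell}{\sqrt{\omega^2-c^2}}d\omega\ge\frac{\pi T}4(b^2-c^2)_+=\int_{|\omega|>c}\frac{|\omega|\,\ell_b}{\sqrt{\omega^2-c^2}}d\omega .
\end{equation}
For $0<a<|\omega|$ we have the elementary formula
\[
\int_a^{|\omega|}\frac{|\omega|}{\sqrt{\omega^2-c^2}}\cdot\frac{2a\,dc}{\pi c\sqrt{c^2-a^2}}=1 .
\]
Integrating (\ref{abel}) over $c>a$ with the weight $2a/(\pi c\sqrt{c^2-a^2})$ thus yields $\int_{|\omega|>a}\ell\ge\int_{|\omega|>a}\ell_b$. The integrals of $\ell$ and $\ell_b$ over $\R$ agree, so $\int_{-a}^a\ell\le\int_{-a}^a\ell_b$ for every $a>0$. The lemma follows because $g$ is a positive superposition of indicator functions of intervals $[-a,a]$. \fin

\head{Proof of Thm.1.2.} Here $b=Kr$. By (\ref{key}) and Lemma 3.2, $\frac12KTr^2\le\frac12KTr\,\Phi(Kr)+\log2$, which is (\ref{sci}). The last assertion holds since $\Phi(Kr)<r$ for $r>r_K$. \fin

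\section{Limit equation}

\subsection{Complete solutions}

A \textit{Schur function} is a holomorphic function on $y>0$ bounded by $1$. We identify it with its boundary values. From now on, convergence of initial conditions means convergence in total variation.

\head{Lemma 4.1.} (i) If Schur functions $F_n$ converge to $F$ pointwise in $y>0$, then $\int\phi F_n\,d\omega\to\int\phi F\,d\omega$ for all $\phi\in L^1(\R)$.

\noindent(ii) Let $F_n(\theta,\lambda)$ be continuous on $S^1\times\{y\ge0\}$. Suppose that for each $\theta$, $F_n(\theta,\cdot)$ are Schur functions converging pointwise in $y>0$ to a function $F$ independent of $\theta$. If $f_0^n\to f_0$ and $f_0$ is regular, then $\int F_n\,df_0^n\to\int gF\,d\omega$.

\head{Proof.} Part (i) holds for Poisson kernels, and these span a dense subspace of $L^1$. In (ii) we may replace $f_0^n$ by $f_0$. Apply (i) with $\phi=\rho(\theta,\cdot)$ and use dominated convergence in $\theta$. \fin

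Let $q$ be bounded and continuous on $\R$. By Lemma 2.1 (iii), the limit
\[
z[q](t,\lambda)=\lim_{s\to-\infty}M_{t,s}(w,\lambda),\qquad y>0,
\]
exists uniformly in $|w|\le1$ and is independent of $w$. It solves (\ref{ric}) and is a Schur function of $\lambda$. The relation $z(t,\lambda)=M_{t,s}(z(s,\lambda),\lambda)$ passes to the boundary, so $z(\cdot,\omega)$ also solves (\ref{ric}) for almost every real $\omega$. Put
\[
\N[q](t)=\int g(\omega)\,z[q](t,\omega)d\omega .
\]
A bounded continuous solution of
\begin{equation}\label{lim}
q(t)=\frac K2\N[q](t),\qquad t\in\R,
\end{equation}
is called a \textit{complete solution}. We again write $\eta=2q/K$. Then $|\eta|\le1$ and (\ref{equi}) holds.

By Lemma 2.1 (iii), locally uniform convergence $q_n\to q$ implies $z[q_n]\to z[q]$ pointwise in $y>0$. Hence, by Lemma 4.1 (i), every sequence of complete solutions with $K_n\to K$ has a subsequence converging locally uniformly to a complete solution for $K$.

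For a constant $q=Re^{i\psi}$ we have $z=e^{i\psi}\zeta_R$, where $\zeta_0=0$ and
\[
\zeta_R(\lambda)=\frac{i\lambda+\sqrt{4R^2-\lambda^2}}{2R}.
\]
Since $\zeta_R(-\omega)=\overline{\zeta_R(\omega)}$, we get $\N[q]=e^{i\psi}\Phi(2R)$. For $K>K_c$, the constant complete solutions are therefore those with $|q|=0$ or $|q|=R_K:=Kr_K/2$.

The next proposition is a form of the weak attraction to the Ott--Antonsen manifold \cite{OA2,DF} that needs no smoothness.

\head{Proposition 4.2.} Let $f_0^n\to f_0$ with $f_0$ regular, let $q^n=K\eta^n/2$ correspond to $f_0^n$, and let $t_n\to\infty$. Then a subsequence of $q^n(t_n+\cdot)$ converges locally uniformly to a complete solution.

\head{Proof.} By (\ref{equi}), a subsequence converges to some $q$. Let $M^n$ be the flow for $q^n$. By Lemma 2.1 (iii), $M^n_{t_n+t,0}(e^{i\theta},\lambda)\to z[q](t,\lambda)$ for $y>0$. Lemma 4.1 (ii) gives $\eta^n(t_n+t)\to\N[q](t)$. \fin

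For a complete solution, we use (\ref{DB}) with $w=z(s,\omega)$ and obtain the analogue of (\ref{key}):
\begin{equation}\label{key2}
\frac2K\int_s^t|q|^2d\tau=\int g\ell_{t,s}\,d\omega+J(t,s),\qquad J(t,s)=\int g\log|1+B_{t,s}\,z(s)|\,d\omega .
\end{equation}
As $J\le\log2$, complete solutions satisfy (\ref{sci}) on every interval.

\subsection{Stability at the transition point}

\head{Proposition 4.3.} Suppose that $g(\omega)<g(0)$ for $\omega\ne0$. If $K=K_c$, the only complete solution is $q\equiv0$. Moreover, the supremum of $\|q\|_\infty$ over all complete solutions tends to zero as $K\to K_c$.

\head{Proof.} We have $\Phi(K_cr)<r$ for all $r>0$. By (\ref{sci}), $T^{-1}\int_{-T}^0|q|^2dt\to0$ as $T\to\infty$. Hence there are $s_n\to-\infty$ with $\int_{s_n-n}^{s_n}|q|^2dt\to0$. Eq.(\ref{duh}) gives
\begin{equation}\label{zsmall}
|z(s,\lambda)|\le2\int_{-\infty}^se^{-y(s-\tau)}|q(\tau)|d\tau,
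\end{equation}
so $z(s_n,\lambda)\to0$ for $y>0$.

Fix $t$. Since $2/K_c=\pi g(0)$, Lemma 3.1 and (\ref{key2}) show that
\[
\int(g(0)-g)\,\ell_{t,s_n}d\omega=J(t,s_n)\le\re\int gB_{t,s_n}z(s_n)\,d\omega .
\]
The right hand side tends to zero by Lemma 4.1 (i). By Lemma 2.1 (ii), $|M_{t,s_n}(0,\omega)|^2\le2\ell_{t,s_n}(\omega)$. Thus $M_{t,s_n}(0,\cdot)\to0$ locally in measure on $\R$, and
\[
\N[q](t)=\lim_{n\to\infty}\int gM_{t,s_n}(0,\omega)d\omega=0 .
\]
The second assertion follows from the first by compactness and translation invariance. \fin

\head{Proof of Thm.1.1 (iii).} By Props.4.2 and 4.3, every limit of translates $q(t_n+\cdot)$ with $t_n\to\infty$ is zero. \fin

\subsection{Reduction to the limit equation}

For $K>K_c$, consider the following property.

\head{(G)} Every nonconstant complete solution satisfies $|q(t)|\to0$ as $t\to-\infty$ and $|q(t)|\to R_K$ as $t\to\infty$.

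\head{Lemma 4.4.} Assume (G). Let $f_0^n\to f_0$, all regular, and suppose that $|q^n(t_n)|\ge\delta>0$ with $t_n\to\infty$. Then $\lim_{t\to\infty}|q^n(t)|=R_K$ for some $n$.

\head{Proof.} Along a subsequence, $q^n(t_n+\cdot)$ converges to a nonzero complete solution, whose modulus tends to $R_K$ by (G). Hence $|q^n|>R_K/2$ on intervals $[a_n,b_n]$ with $a_n\to\infty$ and $b_n-a_n\to\infty$.

Suppose that for infinitely many $n$ there is a first time $\tau_n>b_n$ with $|q^n(\tau_n)|=R_K/2$. A limit of $q^n(\tau_n+\cdot)$ is then a complete solution with $|q(0)|=R_K/2$ and $|q|\ge R_K/2$ on $(-\infty,0]$. This contradicts (G). So for some $n$, $|q^n|>R_K/2$ on $[a_n,\infty)$. By Prop.4.2 and (G), all limits of translates of this $q^n$ at $+\infty$ are constants of modulus $R_K$. \fin

\head{Proposition 4.5.} If $K>K_c$ and (G) holds, then the conclusions of Thm.1.3 hold.

\head{Proof.} The dichotomy is Lemma 4.4 with $f_0^n=f_0$.

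If $|q|\to R_K$ and $f_0^n\to f_0$, continuous dependence gives $t_n\to\infty$ with $|q^n(t_n)|\ge R_K/2$ for large $n$. By Lemma 4.4, the $q^n$ cannot all tend to zero. This proves openness.

To prove density, suppose that $\eta\to0$ for all densities in a neighborhood of a density $f_0$. Let $f^*=(1+\cos\theta)g(\omega)/2\pi$, and let $f^n$ be the solution whose value at time $n$ is
\[
f_n^n=(1-\epsilon_n)f_n+\epsilon_nf^* .
\]
We choose $\epsilon_n>0$ so small that $f_0^n$ lies in the neighborhood and $f_0^n\to f_0$. By Lemma 4.4,
\[
\delta_n:=\sup_{t\ge n/2}(|q(t)|+|q^n(t)|)\to0 .
\]
For $t\ge0$, put $\Delta_n(t)=(q^n-q)(n+t)/\epsilon_n$, $w(t)=M_{n+t,n}(e^{i\theta},\omega)$ and $w^n(t)=M^n_{n+t,n}(e^{i\theta},\omega)$. Then
\begin{equation}\label{Delta}
\frac2K\Delta_n(t)=\frac1{\epsilon_n}\int(w^n(t)-w(t))\,df_n^n+\int w(t)\,df^*-\eta(n+t).
\end{equation}
We claim that
\[
\delta_n':=\sup_{s,\tau\ge0}\Bigl|\int e^{i\omega\tau}w^n(s)w(s)\,df_n^n\Bigr|\to0 .
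\]
Indeed, write the integral as one with respect to $f_0^n$. For each initial phase, the integrand is a Schur function. By (\ref{duh}) it is bounded by $|M^n_{n+s,0}|\le e^{-yn/2}+2\delta_n/y$, uniformly in $s$ and $\tau$. Lemma 4.1 (ii), applied along arbitrary sequences $s_n,\tau_n$, gives the claim.

Apply (\ref{diff}) to the first term of (\ref{Delta}) and (\ref{duh}) to the second. We obtain
\begin{gather*}
\Delta_n(t)=\frac K2\int_0^tk(t-s)\Delta_n(s)ds+\frac K4k(t)+E_n(t),\\
|E_n(t)|\le C\delta_n(1+t)+C\int_0^t\bigl(e^{\delta_n(t-s)}-1+\delta_n'\bigr)|\Delta_n(s)|ds .
\end{gather*}
On the positive axis, the Laplace transform $\tilde k(\xi)=\int g(\omega)(\xi-i\omega)^{-1}d\omega$ is real, with limits $\pi g(0)>2/K$ at $0$ and $0$ at $\infty$. Thus $1-K\tilde k/2$ has a zero $\xi_0>0$. This function is holomorphic and tends to $1$ at infinity in $\re\xi\ge\xi_0/2$. It is therefore bounded away from zero on some line $\re\xi=\sigma\in(\xi_0/2,\xi_0)$.

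Put $\|u\|_\sigma=\|e^{-\sigma t}u\|_{L^2(0,\infty)}$. Each $\Delta_n$ is bounded, so $\|\Delta_n\|_\sigma<\infty$. Plancherel's theorem gives $\|\Delta_n\|_\sigma\le C(1+\|E_n\|_\sigma)$, and Young's inequality gives $\|E_n\|_\sigma\le o(1)(1+\|\Delta_n\|_\sigma)$. Hence $\|E_n\|_\sigma\to0$. The Laplace transform of the equation for $\Delta_n$ at $\xi_0$ now reads $0=\frac12+\tilde E_n(\xi_0)=\frac12+o(1)$, a contradiction. \fin

\section{Bifurcation theory}

It remains to verify (G) in the three cases of Thm.1.3. We start with some estimates. Let $\|q\|_\infty\le R$, $z=z[q]$ and $y>0$. Solutions of (\ref{ric}) satisfy
\[
\frac d{dt}|w|^2=-2y|w|^2+2(1-|w|^2)\re(\bar qw).
\]
Thus the disk $y|w|\le R(1-|w|^2)$ is forward invariant, and it contains $z$. Therefore
\begin{equation}\label{disk}
\frac{|z|}{1-|z|^2}\le\frac Ry,\qquad\frac1{1-|z|^2}\le1+\frac Ry,
\end{equation}
\begin{equation}\label{ent}
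\frac d{dt}\log\frac1{1-|z|^2}=2\re(\bar qz)-\frac{2y|z|^2}{1-|z|^2}.
\end{equation}
These imply $\exp(-2\re\int_s^t\bar qz\,d\tau)\le1+R/y$. If $\|q_j\|_\infty\le R$ and $z_j=z[q_j]$, the propagator of (\ref{diff}) consequently satisfies
\begin{equation}\label{V}
V(t,s):=\exp\int_s^t(i\lambda-\bar q_1z_1-\bar q_2z_2)d\tau,\qquad|V(t,s)|\le\Bigl(1+\frac Ry\Bigr)e^{-y(t-s)} .
\end{equation}

When $g\in W^{4,1}$, we move integrals off the real axis by the usual almost analytic extension $G(x+iy)=\sum_{j=0}^3g^{(j)}(x)(iy)^j/j!$. For a bounded holomorphic $F$, integration by parts gives $\frac d{dy}\int GF\,dx=-\frac16y^3\int g^{(4)}F\,dx$. Integrating over $0<y<1$, we find a complex measure $\mu$ on the strip $0<y\le1$, independent of $F$, such that
\begin{equation}\label{mu}
\int gF\,d\omega=\int F\,d\mu,\qquad\int y^{-3}d|\mu|<\infty .
\end{equation}
In case (b) we even have $\int(1+|\lambda|^2)y^{-3}d|\mu|<\infty$, and (\ref{mu}) also holds for $F$ of linear growth.

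\subsection{Coupling near the transition point}

Convolutions below are $(k*u)(t)=\int_0^\infty k(\tau)u(t-\tau)d\tau$. By (\ref{mu}), $k(\tau)=\int e^{i\lambda\tau}d\mu$ for $\tau\ge0$, and $\int_0^\infty(1+\tau)|k|d\tau<\infty$.

\head{Lemma 5.1.} Let $g\in W^{4,1}$. For $0<R\le1$ there are functions $e_R\ge0$ such that $\int_0^\infty(1+\tau)e_R(\tau)d\tau$ is finite and tends to zero as $R\to0$, and
\[
\bigl|\N[q_1]-\N[q_2]-k*(q_1-q_2)\bigr|\le e_R*|q_1-q_2|\qquad\text{if }\|q_1\|_\infty,\|q_2\|_\infty\le R .
\]

\head{Proof.} By (\ref{diff}) and (\ref{V}),
\[
(z_1-z_2)(t)=\int_{-\infty}^tV(t,s)\bigl(q_1-q_2-z_1z_2(\bar q_1-\bar q_2)\bigr)(s)\,ds .
\]
Integrate with respect to $\mu$. By (\ref{disk}) and (\ref{V}), we may take
\[
e_R(\tau)=\int e^{-y\tau}\Bigl(\min\Bigl\{2+\frac Ry,\,e^{2R\tau}-1\Bigr\}+\Bigl(1+\frac Ry\Bigr)\min\Bigl\{1,\frac Ry\Bigr\}\Bigr)d|\mu| .
\]
The integrand is at most $5y^{-1}e^{-y\tau}$ and tends to zero with $R$. Dominated convergence and (\ref{mu}) finish the proof. \fin

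The next proof uses $\dot q$ as a multiplier, as in the frequency domain methods for Volterra equations \cite{GLS}.

\head{Proposition 5.2.} In case (a), (G) holds if $\varepsilon_0$ is sufficiently small.

\head{Proof.} Put $k_1(u)=\int_u^\infty k\,d\tau$, $e_R^1(u)=\int_u^\infty e_R\,d\tau$, and
\[
Lp=\frac2Kp-k*p+k_1*p .
\]
The real part of the Fourier symbol of $L$ is $2/K-\pi g(\nu)+m(\nu)$. Here $m$ is even and continuous, and for $\nu>0$,
\[
m(\nu)=\int_0^\infty k(\tau)\frac{\sin\nu\tau}\nu d\tau=\int_0^\infty\frac{g(u-\nu)-g(u+\nu)}{\nu u}du>0
\]
by unimodality. Fatou's lemma gives $m(0)\ge-2\int_0^\infty g'(u)u^{-1}du>0$. Thus $\pi g(0)-\pi g(\nu)+m(\nu)$ is continuous and positive, and it tends to $\pi g(0)$ at infinity. It is therefore at least $3c$ for some $c>0$.

Fix $R$ with $\|e_R+e_R^1\|_{L^1}\le\min\{c,1/(4K_c)\}$. By Prop.4.3, we can choose $\varepsilon_0\le K_c$ such that, for $K_c<K<K_c+\varepsilon_0$, all complete solutions satisfy $\|q\|_\infty\le R$, and
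\begin{equation}\label{coer}
\re\int\bar p\,Lp\,dt\ge2c\int|p|^2dt,\qquad p\in L^2(\R).
\end{equation}

Let $q$ be a complete solution and $\Delta_h=q(\cdot+h)-q$. Lemma 5.1 gives
\[
\Bigl|\frac2K\Delta_h-k*\Delta_h\Bigr|\le e_R*|\Delta_h| .
\]
Choose $k_0\in C_c^1(0,\infty)$ with $\|k-k_0\|_{L^1}\le1/(2K)$. Since $|k_0*\Delta_h|\le R\|k_0'\|_{L^1}|h|$, we get $\|\Delta_h\|_\infty\le KR\|k_0'\|_{L^1}|h|$. Hence $q$ is Lipschitz continuous, and $p=\dot q$ satisfies
\begin{equation}\label{first}
\Bigl|\frac2Kp-k*p\Bigr|\le e_R*|p|\quad\text{a.e.}
\end{equation}

Define a $C^1$ function on $\mathbf C$ by
\[
U(q)=\int_0^{|q|}\Bigl(\Phi(2s)-\frac{2s}K\Bigr)ds,\qquad\nabla U(q)=\Phi(2|q|)\frac q{|q|}-\frac2Kq .
\]
Then $U(R_K)>U(0)=0$. For fixed $t$, apply Lemma 5.1 with $q_1=q$ and with $q_2$ equal to the constant $q(t)$. This gives
\begin{equation}\label{second}
\Bigl|\nabla U(q(t))-\int_0^\infty k(\tau)(q(t)-q(t-\tau))d\tau\Bigr|\le\int_0^\infty e_R(\tau)|q(t)-q(t-\tau)|d\tau .
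\end{equation}

Let $I=[t_1,t_2]$ and $p_I=p\,1_I$. For $t\in I$ and $\tau\le t-t_1$, we have
\[
p(t-\tau)=p_I(t-\tau),\qquad q(t)-q(t-\tau)=\int_0^\tau p_I(t-u)du .
\]
For $\tau>t-t_1$, these equalities hold with errors at most $\|p\|_\infty$ and $2R$. Adding (\ref{first}) and (\ref{second}), we therefore obtain, for almost every $t\in I$,
\[
|Lp_I-\nabla U(q)|\le(e_R+e_R^1)*|p_I|+C\beta(t-t_1),\qquad\beta(u)=\int_u^\infty(|k|+e_R)d\tau .
\]
Here $C$ is independent of $I$, and $\beta\in L^1\cap L^2(0,\infty)$. Multiply by $\bar p_I$, integrate, and use (\ref{coer}):
\begin{equation}\label{energy}
c\int_{t_1}^{t_2}|p|^2dt\le U(q(t_2))-U(q(t_1))+C\int_0^\infty\beta(u)|p(t_1+u)|du .
\end{equation}
The right hand side is bounded, so $p\in L^2(\R)$. All limits of translates of $q$ at $\pm\infty$ are then constant complete solutions. By continuity, $|q(t)|$ has limits $R_\pm\in\{0,R_K\}$ as $t\to\pm\infty$.

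Since $p,\beta\in L^2$, the last term of (\ref{energy}) tends to zero as $t_1\to-\infty$. Thus $c\|p\|_{L^2}^2\le U(R_+)-U(R_-)$. If $q$ is not constant, this forces $R_-=0$ and $R_+=R_K$. \fin

\subsection{Large coupling}

In this subsection $g$ is as in case (b), and $m_1=\int|\omega|g\,d\omega$. For a complete solution, integration of (\ref{ric}) shows that $\eta\in C^1$ and
\begin{equation}\label{etadot}
\dot\eta=ib+q-\bar q\int gz^2d\omega,\qquad b(t):=\int\omega gz\,d\omega,\qquad|b|\le m_1 .
\end{equation}

\head{Lemma 5.3.} There is $\delta\in(0,1)$ such that, for all large $K$, every complete solution with $|\eta|\ge1-\delta$ on $\R$ is constant.

\head{Proof.} Let $\delta\le1/40$. Constants $C$ depend only on $g$, and $o(1)$ refers to $K\to\infty$ with $\delta$ fixed. Write $q=R(t)e^{i\psi(t)}$ and $\zeta=e^{-i\psi}z$. Then $K/4\le R\le K/2$ and
\begin{equation}\label{zeta}
\dot\zeta=i(\lambda-\dot\psi)\zeta+R(1-\zeta^2),\qquad\int g\zeta\,d\omega=|\eta|=\frac{2R}K .
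\end{equation}
Integrating the first equation against $g$ and taking imaginary parts gives
\begin{equation}\label{psi}
|\eta|\dot\psi=\re\int\omega g\zeta\,d\omega-R\im\int g(\zeta-1)^2d\omega .
\end{equation}
Since $\int g|\zeta-1|^2d\omega\le2-2|\eta|\le2\delta$, we have $|\dot\psi|\le4K\delta$ for large $K$.

As $\Phi(\infty)=1$, we have $r_K>1-\delta$ for large $K$. Put $\zeta_*=\zeta_{R_K}$ and
\[
\xi=\zeta-\zeta_*,\qquad P=\sup_t|\dot\psi|,\qquad X=\sup_t|R-R_K| .
\]
By (\ref{zeta}),
\begin{equation}\label{xi}
\dot\xi=\bigl(i(\lambda-\dot\psi)-R\zeta-R_K\zeta_*\bigr)\xi-i\dot\psi\zeta_*+(R-R_K)(1-\zeta\zeta_*).
\end{equation}

First let $|\lambda|\le\delta K$. A solution of the differential equation in (\ref{zeta}) lying in the unit disk satisfies $\frac d{dt}|\zeta-1|\le5K\delta-\frac K4|\zeta-1|$ as long as $|\zeta-1|\le1$. Our $\zeta$ is the limit of the solutions starting from $1$ at times $s\to-\infty$. Hence $|\zeta-1|\le20\delta$, and likewise $|\zeta_*-1|\le20\delta$. So $\re(R\zeta+R_K\zeta_*)\ge K/4$ and $|1-\zeta\zeta_*|\le40\delta$. Eq.(\ref{xi}) gives
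\[
|\xi|\le\frac CK(P+\delta X),\qquad|\lambda|\le\delta K .
\]
For the other points of the strip $0<y\le1$, (\ref{V}) and (\ref{xi}) give $|\xi|\le CKy^{-2}(P+X)$. Note that
\[
\int_{|\lambda|>\delta K}K(K+|\lambda|)y^{-2}d|\mu|=o(1).
\]

Both terms on the right of (\ref{psi}) vanish for $\zeta_*$ by symmetry. Using (\ref{mu}) in (\ref{zeta}) and (\ref{psi}), we obtain
\begin{align*}
X&\le\frac K2\sup_t\int|\xi|\,d|\mu|\le C(P+\delta X)+o(1)(P+X),\\
P&\le2\sup_t\int\bigl(|\lambda|+K|\zeta+\zeta_*-2|\bigr)|\xi|\,d|\mu|\le C\delta(P+\delta X)+o(1)(P+X).
\end{align*}
Thus $P+\delta X\le(C\delta+o(1))(P+\delta X)$. Choosing first $\delta$ small and then $K$ large gives $P=X=0$. \fin

\head{Proposition 5.4.} In case (b), (G) holds if $K_1$ is sufficiently large.

\head{Proof.} Fix $\delta$ as in Lemma 5.3. There is $\delta'>0$ such that every Schur function $F$ with $|\int gF|\le1-\delta$ satisfies $|\int gF^2|\le1-\delta'$. Otherwise Montel's theorem and Lemma 4.1 (i) would give such an $F$ with $|\int gF^2|=1$. Then $F^2$, and hence $F$, would be a unimodular constant, which is impossible. By (\ref{etadot}),
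\begin{equation}\label{grow}
\frac1K\frac d{dt}|q|^2\ge\delta'|q|^2-|q||b|\qquad\text{whenever }|\eta|\le1-\delta .
\end{equation}

We claim that, for large $K$, a complete solution with $|\eta|\le1-\delta$ on $\R$ is zero. Integration of (\ref{grow}) gives
\begin{equation}\label{qb}
\int_s^t|q|^2d\tau\le\frac1{\delta'^2}\int_s^t|b|^2d\tau+\frac2{K\delta'}|q(t)|^2 .
\end{equation}
Put
\[
\kappa_s(\lambda)=\frac{|z(s,\lambda)|}{1-|z(s,\lambda)|},\qquad\gamma(s)=\int\frac{\kappa_s}y\,d|\mu| .
\]
By (\ref{disk}), $\kappa_s\le K/y$, so $\gamma$ is bounded. The function $\log(1+B_{t,s}z(s))$ is holomorphic, bounded by (\ref{DB}), and of modulus at most $\kappa_s$. Hence $|J(t,s)|\le\gamma(s)$ by (\ref{mu}). Further, (\ref{ent}) and (\ref{DB}) give
\[
y\int_s^t|z(\tau,\lambda)|^2d\tau\le\ell_{t,s}(\lambda)+2\kappa_s(\lambda).
\]
Since $|b|^2\le C\int|z|^2d|\mu|$ by (\ref{mu}), the Poisson formula for $\ell_{t,s}$ yields
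\[
\int_s^t|b|^2d\tau\le C\int\Pi\,\ell_{t,s}\,d\omega+C\gamma(s),\qquad\Pi(\omega)=\int\frac{d|\mu|(\lambda)}{|\omega-\lambda|^2},
\]
where $C$ depends only on $g$. The function $\Pi$ is bounded and tends to zero at infinity, while $g$ is locally bounded below. Thus for each $\epsilon>0$ we have $\Pi\le\epsilon+C_\epsilon g$. By Lemma 3.1 and (\ref{key2}),
\[
\int\Pi\,\ell_{t,s}\,d\omega\le\Bigl(\pi\epsilon+\frac{2C_\epsilon}K\Bigr)\int_s^t|q|^2d\tau+C_\epsilon\gamma(s).
\]
Choose $\epsilon$ small and then $K$ large. Then (\ref{qb}) becomes
\[
\int_s^t|q|^2d\tau\le C'\bigl(\gamma(s)+|q(t)|^2\bigr).
\]
Hence $q\in L^2(\R)$, and $q\to0$ at $\pm\infty$ by (\ref{equi}). By (\ref{zsmall}) and dominated convergence, $\gamma(s)\to0$ as $s\to-\infty$. Letting $s\to-\infty$ and $t\to\infty$ proves the claim.

For large $K$, the right hand side of (\ref{grow}) is positive when $|\eta|=1-\delta$. This level is therefore met at most once, and is crossed upward. By the claim and Lemma 5.3, a nonconstant complete solution must cross it. The limits of its translates at $-\infty$ are zero by the claim. Those at $+\infty$ are nonzero constants by Lemma 5.3. This is (G). \fin

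\subsection{Mixtures of Lorentzian distributions}

\head{Proposition 5.5.} In case (c), (G) holds for every $K>K_c$.

\head{Proof.} Let $q$ be a complete solution and write $z=z(t,iy)$. By the Poisson formula, $\eta=\int z\,\varrho(dy)$. Put
\[
H(t)=\int y\log\frac1{1-|z|^2}\,\varrho(dy)-\frac K2|\eta|^2,\qquad Q=\frac{yz}{1-|z|^2}.
\]
By (\ref{disk}), the integrand and $|Q|$ are at most $K/2$. Since $yz=Q-\bar Qz^2$, Eq.(\ref{ric}) takes the form $\dot z=v-\bar vz^2$ with $v=q-Q$. In particular $\dot z$ is bounded, and
\[
|\dot z|^2=(1+|z|^4)|v|^2-2\re(\bar v^2z^2)\le2\re(\bar v\dot z).
\]
Therefore
\[
\frac{dH}{dt}=-2\re\int\bar v\dot z\,\varrho(dy)\le-\int|\dot z|^2\varrho(dy)\le-|\dot\eta|^2 .
\]
As $H$ is bounded, $\dot q\in L^2(\R)$. As in Prop.5.2, $|q|$ has limits $R_\pm\in\{0,R_K\}$ at $\pm\infty$.

Let $H_*(R)$ be the value of the expression for $H$ at $z=\zeta_R(iy)$ and $\eta=\Phi(2R)$. By dominated convergence, $H(t)\to H_*(R_\pm)$ as $t\to\pm\infty$. For $z=\zeta_R(iy)$ we have $Q=R$, so
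\[
H_*'(R)=2\Bigl(R-\frac K2\Phi(2R)\Bigr)\int\frac{\partial\zeta_R(iy)}{\partial R}\,\varrho(dy)<0,\qquad0<R<R_K .
\]
Thus $H_*(R_K)<H_*(0)$. If $q$ is not constant, then $H_*(R_+)<H_*(R_-)$, which forces $R_-=0$ and $R_+=R_K$. \fin

\head{Proof of Thm.1.3.} Combine Prop.4.5 with Props.5.2, 5.4 and 5.5. \fin

\end{document}
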